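# Finite-time bubble towers from smooth data for energy-critical wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 6$ and every $J\ge1$ we construct a radial solution of the focusing energy-critical wave equation on $\mathbb R^{1+d}$, with $C_c^\infty$ data, that blows up in finite time by concentrating exactly $J$ ground states at one point. The same proof gives finite-time towers of any length, from smooth data, for $k$-equivariant wave maps with $k\geq2$ and for the equivariant Yang–Mills equation on $\mathbb R^{1+4}$. It also gives one-bubble blow-up from smooth data in dimension five.

## 1. Introduction

### 1.1. The result

Let $D=r\partial_r$. We study three equations of the form
$$\mathcal E(\phi):=D^2\phi-r^2\partial_t^2\phi-F(\phi)=0. \tag{1}$$

- **(NLW)** Radial solutions of $u_{tt}-\Delta u=|u|^{4/(d-2)}u$ on $\mathbb R^{1+d}$, with $k=\frac{d-2}2$ and $\phi=r^ku$.
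- **(WM)** $k$-equivariant wave maps $\mathbb R^{1+2}\to\mathbb S^2$, with $k\in\mathbb N$.
- **(YM)** Equivariant Yang–Mills fields on $\mathbb R^{1+4}$, with $k=2$.

Each has a static solution $Q(r)=ar^k(1+O(r^2))$, with limit $Q_\infty$ at infinity, and an associated sign $\iota$:

| | $F(\phi)$ | $Q(r)$ | $a$ | $Q_\infty$ | $\iota$ |
|---|---|---|---|---|---|
| NLW | $k^2\phi-\lvert\phi\rvert^{2/k}\phi$ | $a(r+r^{-1})^{-k}$ | $(d(d-2))^{k/2}$ | $0$ | $1$ |
| WM | $\frac{k^2}2\sin2\phi$ | $2\arctan r^k$ | $2$ | $\pi$ | $-1$ |
| YM | $2\phi(1-\phi)(2-\phi)$ | $2r^2/(1+r^2)$ | $2$ | $2$ | $-1$ |

The energy norm is $\|(f,g)\|^2=\int_0^\infty(f_r^2+r^{-2}f^2+g^2)\,r\,dr$. For (NLW) it is equivalent to the $\dot H^1\times L^2$ norm of $r^{-k}(f,g)$. Put
$$\Lambda Q=DQ,\qquad \kappa=\int_0^\infty(\Lambda Q)^2r\,dr,\qquad \gamma=2k^2a^2/\kappa .$$
We reverse time, so that blow-up occurs as $t\downarrow0$.

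**Theorem.** *Let $k\ge2$ (that is, $d\geq 6$ for (NLW)) and $J\ge1$, or consider (NLW) with $d=5$ and $J=1$. There is a classical solution $\phi$ of (1) on a time interval $(0,t_0]$ with the following properties.*

1. *The data at $t=t_0$ are $C^\infty$: the functions $r^{-k}(\phi,\phi_t)(t_0)$ are smooth on $\mathbb R^{2k+2}$. For large $r$ the data equal a constant solution. For (NLW), $(u,u_t)(t_0)\in C_c^\infty\times C_c^\infty$.*

2. *There are scales $\lambda_J\ll\dots\ll\lambda_1\ll t$ and a pair $(\phi_0^*,\phi_1^*)$ of finite norm such that*
$$\lim_{t\downarrow0}\Big\|\Big(\phi(t)-\sum_{j=1}^J\iota^{J-j}Q\big(\cdot/\lambda_j(t)\big)-\phi_0^*,\ \phi_t(t)-\phi_1^*\Big)\Big\|=0 .$$

3. *If $k>2$ or $j=1$, then $\lambda_j(t)=c_j\,t\,|\log t|^{-\beta_j}$, where*
$$\beta_1=\frac1{2k-2},\quad c_1^{2k-2}=\frac{4^k\beta_1}{\gamma},\qquad \beta_j=\frac{1+k\beta_{j-1}}{k-2},\quad c_j^{k-2}=\frac{\beta_jc_{j-1}^k}{\gamma}\quad(j\ge2).$$
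*If $k=2$ and $j\ge2$, then $\lambda_j'/\lambda_j=(\sqrt\gamma+o(1))/\lambda_{j-1}$.*

In particular the blow-up is of type II: the solution stays bounded in the energy space. For (WM) and (YM) it is smooth for $t>0$. For (NLW), whose nonlinearity is not smooth at $0$, it is smooth and positive in $r\le t$ and $C^2$ everywhere. No stability is claimed.

### 1.2. Previous results and what is new

Soliton resolution [DKM, CDKM, JL2, JL3] says that radial type II solutions of (NLW), and equivariant wave maps, split into bubbles and radiation. It does not say which configurations occur.

For (NLW), finite-time type II blow-up was constructed by Krieger, Schlag and Tataru for $d=3$ [KST1], by Hillairet and Raphaël for $d=4$ with smooth data [HR], by Jendrej for $d=5$ [J1], and by Samuelian for $d=4,5$ [S]. These solutions have one bubble. Jendrej [J2] constructed an infinite-time two-bubble for $d=6$.

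For (WM) with $k\ge2$ and for (YM), one-bubble blow-up is due to Rodnianski and Sterbenz [RS], Krieger, Schlag and Tataru [KST2], and Raphaël and Rodnianski [RR]. The last paper obtains the rate of $\lambda_1$ above from smooth data. For (YM), our constant $c_1=\sqrt{2/3}$ is the one predicted in [BOS].

Hwang and Kim [HK] built infinite-time wave map towers for $k\ge3$. Finite-time towers are known for (WM) with $k=2$, by Jendrej and Krieger [JK] for $J=2$ and by Krieger and Palacios [KP] for all $J$. These are finite-energy solutions with outer scale $t|\log t|^{-\beta}$, $\beta>3/2$, and they are not asserted to be smooth.

To my knowledge, the following consequences of the theorem are new.

- Finite-time type II blow-up exists for (NLW) in every dimension $d\ge6$, and every number of bubbles occurs.
- Finite-time towers exist for (WM) with $k\ge3$ and for (YM).
- Finite-time towers form from $C^\infty$ data, in all three models.
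- In dimension five, $C_c^\infty$ data can blow up at the rate $t/|\log t|$.

There is no conflict with [JYZ], which excludes smooth *radiation* $(\phi_0^*,\phi_1^*)$ for (WM).

### 1.3. Method

We start from the asymptotic expansion of two-bubble wave maps by Jendrej and Lawrie [JL1]. There, each bubble is corrected by profiles that invert the linearized operator on the bubble's acceleration and on its neighbour's tail. Solvability of the profile equations dictates the law $\lambda''=\gamma\lambda^{k-1}\mu^{-k}$ for a bubble of scale $\lambda$ inside one of scale $\mu$.

We apply this mechanism in similarity variables. Smoothness across the light cone then supplies the outermost bubble with a neighbour, namely its own mirror image, and this drives the collapse.

We iterate the expansion on shrinking complex sectors in $\sigma=-\log t$, in the spirit of Neishtadt's averaging [N]. Wave and elliptic corrections alternate, as in [KST1, JK]. Each step gains a power of $\sigma$ and moves the sector by a bounded amount. So about $\sigma$ steps are available at time $\sigma$, and the final error is $O(e^{-c\sigma\log\sigma})=O(t^\infty)$.

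This error is removed by solving (1) with $r$ as the evolution variable. That step replaces the energy–virial estimates of [JL1] and avoids the unstable mode of the ground state. For $k=2$, inner bubbles are added one at a time using the profiles of [JL1].

### 1.4. Elementary facts

Let $P=F'(Q)-k^2$ and $L=D^2-k^2-P$. In all three models,
$$F(Q_\infty+\iota\phi)=\iota F(\phi),\qquad Q(1/r)=Q_\infty+\iota Q(r),\qquad L\Lambda Q=0. \tag{2}$$
Let $\Gamma$ be a real solution of $L\Gamma=0$ with $\Lambda Q\,D\Gamma-\Gamma\,D\Lambda Q=1$. In a narrow sector around $(0,\infty)$ these functions are holomorphic. With $\varpi=\min(|r|,|r|^{-1})$ we have $P=O(\varpi^2)$, $\Lambda Q=O(\varpi^k)$ and $\Gamma=O(\varpi^{-k})$, and likewise for their $D$-derivatives.

Since $P\Lambda Q=(D^2-k^2)\Lambda Q$, integration by parts gives
$$\int_0^\infty r^kP\Lambda Q\frac{dr}r=2k^2\iota a,\qquad \int_0^\infty P(\Lambda Q)^2\frac{dr}r<0,\qquad \int_0^\infty (D\Lambda Q)\Lambda Q\,r\,dr=-\kappa. \tag{3}$$
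We write $\mathcal L=D^2-k^2-r^2\partial_t^2$ and $\iota_j=\iota^{J-j}$.

## 2. The free wave equation on complex sectors

In Sections 2–4 we assume $k\ge5/2$, or $J=1$ and $k\geq 3/2$. The letter $c$ denotes small positive constants depending only on the model and on $J$.

### 2.1. Coordinates and domains

Set
$$\sigma=-\log t,\qquad\rho=\frac rt,\qquad y=\frac{\rho}{1+\sqrt{1-\rho^2}},\qquad\zeta=\frac{t-r}{t+r}=\frac{1-\rho}{1+\rho}.$$
Then $D=\rho\partial_\rho$ and $y\partial_y=\sqrt{1-\rho^2}\,D$. Hence
$$\mathcal L=D^2-k^2-\rho^2(\partial_\sigma+D)(\partial_\sigma+D+1)=(y\partial_y)^2-k^2-\rho^2\mathcal T, \tag{4}$$
where $\mathcal T=\partial_\sigma^2+\partial_\sigma+2D\partial_\sigma$. In the hyperbolic coordinates $(s,y)$, with $s=\sigma-\frac12\log(1-\rho^2)$,
$$\mathcal L=(y\partial_y)^2-k^2-\frac{\rho^2}{1-\rho^2}(\partial_s^2-\partial_s). \tag{5}$$

Fix $0<\vartheta\ll\varepsilon\ll1$. Let $\mathcal Z$ be the interior of the convex hull of $\{|\zeta|\le\varepsilon\}\cup\{1\}$, and let $\Omega$ be the corresponding domain in $\rho$. It contains $(0,1]$, and the light cone $\rho=1$ is an *interior* point. On $\Omega$ we have
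$$|\rho|<2,\qquad |\arg\rho|+|\arg y|\lesssim\sqrt\varepsilon,\qquad |\rho|\approx|y|\approx|1-\zeta|\approx1-|\zeta|.$$
Integrals in $\rho$ or $y$ are taken along the real axis and arcs of circles centred at $0$.

The domain $\mathcal Z$ is invariant under $\zeta\mapsto ze^{-\tau}\zeta$ for $0\le z\le1$ and $|\arg\tau|\le\vartheta$. Indeed, an outer unit normal $\mathbf n$ at a boundary point $\zeta$ satisfies $\operatorname{Re}(\zeta\bar{\mathbf n})\ge\varepsilon$. So the field $-e^{i\psi}\zeta$ points inward for $|\psi|\le\vartheta$.

Let $S_T=\{\sigma:|\arg(\sigma-T)|<\vartheta\}$, with $T$ large. **All constants are independent of $T$.** After replacing $T$ by $T+C$, we can make bounded shifts of $\sigma$ and use Cauchy's estimates on unit discs in $\sigma$. Each lemma below does this a bounded number of times. The domain $\Omega$ never shrinks. All functions in the lemmas of Sections 2–4 are holomorphic.

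### 2.2. Weights

Put $\beta_0=-\beta_1$, so that $(k-2)\beta_j-k\beta_{j-1}=1$ for $1\le j\le J$. For $0\le j\le J$ define
$$q_j=|\sigma|^{-\beta_j},\qquad\omega_j=\min\Big(\frac{|\rho|}{q_j},\frac{q_j}{|\rho|}\Big).$$
Also let
$$\omega=\max_{1\le j\le J}\omega_j,\qquad \theta=\min\Big(1,\frac{|\rho|}{q_J}\Big),\qquad e_j=\frac{q_j^2}{|\sigma|}=\Big(\frac{q_j}{q_{j-1}}\Big)^k\quad(j\ge1).$$
Corrections will be measured by the weight
$$m=\begin{cases}e_J\,\omega^k,&|\rho|\le q_J,\\ e_j\,\omega^{1/2-k}+|\rho|^2/|\sigma|,&q_j<|\rho|\le q_{j-1},\ 2\le j\le J,\\ e_1\,\omega^{1/2-k},&q_1<|\rho|<2,\end{cases}$$
and errors by $\theta m$.

Say that a positive function $w(|\rho|)$ has *slope at most $p$* if $w(x)\lesssim w(x')\max(x/x',x'/x)^p$. We have $m\approx e_j$ on both sides of $|\rho|=q_j$. Thus $m$ has slope at most $k-\frac12$ on $|\rho|\ge q_J$. For $1\le i\ne j\le J$,
$$e_j\omega_j^k\lesssim m\lesssim e_j\omega_j^{1/2-k},\qquad \omega_i\omega_j\lesssim|\sigma|^{-c},\qquad |\rho|\omega_j\lesssim|\sigma|^{-c}, \tag{6}$$
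where the bounds involving only $j$ also hold when $J=1$. Moreover
$$m\lesssim|\sigma|^{-c}\omega^k. \tag{7}$$
To check (7) between $q_j$ and $q_{j-1}$, use $e_j=(\omega_j\omega_{j-1})^k\lesssim\omega^{2k}$. This gives $e_j\omega^{1/2-k}\lesssim e_j^{1/(4k)}\omega^k$. For $j\ge2$ it also gives
$$|\rho|^2/|\sigma|=\omega_{j-1}^k\omega_j^{k-2}\le\omega_{j-1}^k\omega_j^{1/2}\le e_j^{1/(4k)}\omega^k .$$

### 2.3. A right inverse of $\mathcal L$

**Lemma 1.** *Let $0\le\nu\le1$ and $|f|\le|\sigma|^{-\nu}\theta m$ on $S_T\times\Omega$. There is $h$ on $S_{T+C}\times\Omega$ with $\mathcal Lh=f$ and $|h|\lesssim|\sigma|^{-\nu}m$. If $f$ is real for real arguments, so is $h$.*

*Proof.* Define $\nu'$ by $|\sigma|^{-\nu'}=|\sigma|^{-\nu}m|_{\rho=1}$. The slope bound gives $|f|\lesssim|\sigma|^{-\nu'}|\rho|^{1/2-k}$.

**Step 1: a solution regular at the cone.** Let $U=t-r$, $V=t+r$, $v=-\log V$ and $w=(1-\zeta)^{1/2}h$. The equation becomes
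$$-(V-U)^2\partial_U\partial_V(V^{1/2}w)=V^{1/2}\big[(k^2-\tfrac14)w+(1-\zeta)^{1/2}f\big].$$
Integrate from $U=0$ and from $v=T'=T+C$. It suffices to solve $w=\mathcal K[(k^2-\frac14)w+(1-\zeta)^{1/2}f]$ on $S_{T'}\times\mathcal Z$, where
$$\mathcal Kw(v,\zeta)=\zeta\int_0^{v-T'}\!\!\int_0^1\frac{e^{-\tau/2}\,w(v-\tau,z\zeta e^{-\tau})}{(1-z\zeta e^{-\tau})^2}\,dz\,d\tau .$$
The $\tau$-path is a segment, and the invariance of $\mathcal Z$ makes the operator well defined.

Use the norm $\sup|v|^{\nu'}(1-|\zeta|)^N|w|$. For $x\ge0$ let
$$I(x)=\int_0^1\frac{|\zeta|\,dz}{(1-z|\zeta|e^{-x})^{N+2}}\le\frac{e^x}{N+1}(1-|\zeta|e^{-x})^{-N-1}.$$
Treating $|\zeta|\le\frac12$ and $|\zeta|\ge\frac12$ separately, we find $\int_0^1I\lesssim N^{-1}(1-|\zeta|)^{-N}$, uniformly in $N$. Since $I$ decreases, the same bound holds for $I(x)$ when $x\ge1$. Also $|v|\le|v-\tau|(1+|\tau|)$ and $\operatorname{Re}\tau\approx|\tau|$.

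Hence $\|\mathcal K\|=O(1/N)$. Fix a large $N\in k+\frac12+\mathbb N$. A Neumann series gives a solution with $|h|\lesssim|\sigma|^{-\nu'}|\rho|^{-N}$.

**Step 2: its singularity at the axis.** On $|y|\le\frac14$, (5) gives
$$((y\partial_y)^2-k^2)h=f+\frac{\rho^2}{1-\rho^2}(\partial_s^2-\partial_s)h=:\tilde f. \tag{8}$$
If $N-1>k$, Cauchy's estimate gives $\tilde f=O(|\sigma|^{-\nu'}|y|^{1-N})$. Integrating this ODE from $y=\frac14$ improves $N$ to $N-1$. We repeat until $N=k+\frac12$, at which point $\tilde f=O(|\sigma|^{-\nu'}|y|^{1/2-k})$.

Whenever $\tilde f$ is bounded by a weight of slope less than $k$, the particular solution
$$-\frac1{2k}\Big(y^{-k}\int_0^yx^k\tilde f\,\frac{dx}x+y^k\int_y^{1/4}x^{-k}\tilde f\,\frac{dx}x\Big) \tag{9}$$
is bounded by a constant times that weight. It differs from $h$ by a combination of $y^{\pm k}$, whose coefficients are read off at $y=\frac14$. Therefore
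$$h=B(\sigma)\rho^{-k}+O(|\sigma|^{-\nu'}|\rho|^{1/2-k}),\qquad|B|\lesssim|\sigma|^{-\nu'}. \tag{10}$$

**Step 3: removing the singularity.** Increase $T'$ by a constant and set
$$h_B=(1-\zeta)^k\int_{\mathcal C}B(v-\tau)\,e^{-k\tau}\big[(1-e^{-\tau})(1-\zeta e^{-\tau})\big]^{-k-1/2}d\tau .$$
The contour $\mathcal C$ runs from $v-T'$ straight towards $0$, once around the circle $|\tau|=c|1-\zeta|$, and back. The power is continued along the contour. With $t'=Ve^\tau$, the function $h_B$ is a constant multiple of
$$r^k\int B(-\log t')\,t'^k\big((t'-t)^2-r^2\big)^{-k-1/2}dt',$$
where the endpoints are fixed. The kernel solves the radial wave equation in dimension $2k+2$, so $\mathcal Lh_B=0$.

On $\mathcal C$, both factors in the square bracket have modulus $\gtrsim\min(1,|\tau|)$. Hence $|h_B|\lesssim|\sigma|^{-\nu'}|\rho|^{-k}$, and Step 2 applies to $h_B$. Substitute $\tau=(1-\zeta)z$ and let $\zeta\uparrow1$. By dominated convergence,
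$$(1-\zeta)^kh_B\to B(v)\int_\infty^{(0+)}(z(1+z))^{-k-1/2}dz .$$
This Hankel integral is nonzero: in terms of Euler's gamma function, its modulus is $2\pi\Gamma(2k)/\Gamma(k+\frac12)^2$. Subtracting a fixed multiple of $h_B$ from $h$, we may assume $B=0$ in (10).

**Step 4: the sharp weight.** Let $m_*=\theta^{-1/2}m$, which has slope at most $k-\frac12$ everywhere. So do the weights
$$w_l=|\sigma|^{-\nu}m_*+|\sigma|^{-\nu'}|\rho|^{\min(l+1/2-k,\;k-1/2)},\qquad l=0,1,\dots$$
We know that $|h|\lesssim w_0$. If $|h|\lesssim w_l$, then $|\tilde f|\lesssim w_{l+1}$ by (8). Since $h$ has no $y^{-k}$ term, (9) gives $|h|\lesssim w_{l+1}$. After $2k$ steps, $|h|\lesssim|\sigma|^{-\nu}m_*$.

For $|\rho|\le q_J$ we now have $|\tilde f|\lesssim|\sigma|^{-\nu}e_J\theta^{k+1}$. Integrating (8) from $0$ gives $h=A(s)y^k+O(|\sigma|^{-\nu}e_J\theta^{k+1})$. Evaluation at $|\rho|\approx q_J$ bounds $A$, and $|h|\lesssim|\sigma|^{-\nu}m$ follows.

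For reality, average $h(\sigma,\rho)$ with $\overline{h(\bar\sigma,\bar\rho)}$. ∎

## 3. The tower and its mirror image

For $\xi=(\xi_1,\dots,\xi_J):S_T\to\mathbb C^J$ put
$$b_j=c_j\sigma^{-\beta_j}e^{\xi_j},\qquad b_0=4/b_1,\qquad\xi_0=-\xi_1.$$
We call $X=(\xi,\sigma\xi',\sigma\xi'')$ the *jet* of $\xi$ and assume $|X|<\vartheta$. Then $b_j\in\Omega$ and $|b_j|\approx q_j$ for $j\geq1$. Define
$$\Phi_\xi=\sum_{j=1}^J\iota_j\big[Q(2y/b_j)+\iota\,Q(yb_j/2)\big]. \tag{11}$$
By (2), each bracket is invariant under $y\mapsto1/y$, that is, under a change of sign of $\sqrt{1-\rho^2}$. Thus $\Phi_\xi$ is holomorphic on $S_T\times\Omega$, including at the light cone.

For (NLW) all summands have small argument, so $\operatorname{Re}\Phi_\xi\approx\omega^k$. By (7), this persists after adding $O(m)$. We use the holomorphic extension of $F|_{(0,\infty)}$ to the right half-plane.

Write $P_j=P(\rho/b_j)$ and $Z_j=\Lambda Q(\rho/b_j)$. If $|g|\le|\sigma|^{-\nu}m$ on $S_T\times\Omega$, with $0\le\nu\le1$, then on $S_{T+C}$
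$$\Big|\int_0^1(\mathcal Lg-P_jg)Z_j\frac{d\rho}\rho\Big|\lesssim|\sigma|^{-\nu-c}e_j. \tag{12}$$
Indeed, on the real interval $(0,1]$, Cauchy's estimates control all $(\partial_\sigma,D)$-derivatives of $g$. Use the first form of (4) and integrate by parts, with $(D^2-k^2-P_j)Z_j=0$. By (6), both the boundary term at $1$ and the terms carrying $\rho^2$ are $O(|\sigma|^{-\nu}e_jq_j^{1/2})$.

**Lemma 2.** *Fix $K$, and let $|g|\le Km$ on $S_T\times\Omega$, with $T$ large depending on $K$. Put*
$$R=\mathcal E(\Phi_\xi+g),\qquad M_j=\frac{\iota_j\sigma}{\kappa b_j^2}\int_0^1R\,Z_j\frac{d\rho}\rho .$$
*For $\sigma\in S_{T+C}$, with constants depending on $K$:*

*(a)* $|R-\mathcal Lg|\lesssim\theta m$.

*(b)* $\big|F'(\Phi_\xi+g)-k^2-\sum_jP_j\big|\lesssim|\sigma|^{-c}\theta$.

*(c)* $M_j=\sigma(\xi_j''-\xi_j')+\beta_j\big(1-e^{(k-2)\xi_j-k\xi_{j-1}}\big)+O(|\sigma|^{-c})$.

*For fixed $g,\sigma,\rho$, both $R-\mathcal Lg$ and the remainder in (c) are holomorphic functions of the value of $X$. Their $X$-derivatives satisfy the same bounds for $|X|\le\vartheta/2$.*

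*Proof.* Let $Q^{(l)}$ run over the $2J$ bubbles in (11), with the signs $\pm$ they have there. Each solves $(y\partial_y)^2Q^{(l)}=F(Q^{(l)})$. By (4),
$$R-\mathcal Lg=\sum_l\pm F(Q^{(l)})-F(\Phi_\xi+g)+k^2g-\rho^2\mathcal T\Phi_\xi. \tag{13}$$

At a given point choose $i\geq1$ with $\omega_i=\omega$, and let $\Sigma=\sum_{0\le l\le J,\,l\ne i}\omega_l^k$. Then $\Phi_\xi$ differs by $O(\Sigma)$ from $Q(2y/b_i)$ or from $Q_\infty+\iota Q(2y/b_i)$. The definitions give $\Sigma\lesssim\min(\omega^k,|\sigma|^{-c}\theta^k)$ and
$$\Sigma\lesssim\begin{cases}e_J\omega^k,&|\rho|\le q_J,\\ e_j\omega^{-k}+\mathbf 1_{j\ge2}\,|\rho|^2/|\sigma|,&q_j\le|\rho|\le q_{j-1}.\end{cases}$$
For the second line we used $(\omega_j\omega_{j-1})^k=e_j$, together with $\omega_l^k\le e_j$ for $l>j$ and $\omega_l^k\le e_{j-1}\omega_{j-1}^k\le|\rho|^2/|\sigma|$ for $l\le j-2$.

(a) Within distance $O(\omega^k)$ of $0$ or $Q_\infty$ we have $F'-k^2=O(\omega^2)$. Hence the first three terms of (13) sum to $O(\omega^2(\Sigma+m))=O(\theta m)$.

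The first two derivatives of $\log b_j$ are $O(1/|\sigma|)$. Thus the last term of (13) is $O(|\rho|^2\omega^k/|\sigma|)=O(\theta m)$. To bound $D\partial_\sigma\Phi_\xi$ here, apply Cauchy's estimate to the explicit function (11) on the domain built with $2\varepsilon$.

(b) The function $F'$ is Hölder continuous with exponent $\alpha=\min(1,2/k)$, and $k\alpha\ge1$. So
$$F'(\Phi_\xi+g)-k^2-P(2y/b_i)=O((\Sigma+m)^\alpha)=O(|\sigma|^{-c}\theta).$$
Since $2y=\rho(1+O(\rho^2))$, replacing $P(2y/b_i)$ by $P_i$ costs $O(|\rho|^2\omega_i^2)$. The other $P_l$ are $O(\omega_l^2)$. Both errors are $O(|\sigma|^{-c}\theta)$.

(c) By (12), we may replace $R$ in the definition of $M_j$ by $R-\mathcal Lg+P_jg$. The integrand is then $O(e_j\omega_j^{1/2})$, by (a) and (6). For any fixed $c'>0$ we may therefore restrict to $|\log(\rho/q_j)|\le c'\log|\sigma|$.

In this range the next outer bubble equals $\iota\iota_ja(\rho/b_{j-1})^k$ to leading order. For $j=1$ that bubble is the mirror term $\iota\iota_1Q(yb_1/2)$. Taylor expansion of (13) gives
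$$R-\mathcal Lg+P_jg=-\iota_j\rho^2\mathcal T[Q(\rho/b_j)]-\iota\iota_ja(\rho/b_{j-1})^kP_j+O(|\sigma|^{-c}e_j).$$
The neglected terms come from the remaining bubbles, from nonlinear remainders, and from replacing $2y$ by $\rho$. Each is bounded by $|\sigma|^{Cc'}e_j$ times a fixed negative power of $|\sigma|$, so the expansion holds for small $c'$.

Extend the two explicit integrals to $(0,\infty)$ and rotate the contour. By (3),
$$\iota_j\int_0^1RZ_j\frac{d\rho}\rho=\kappa\Big[b_j(b_j''-b_j')-\gamma\Big(\frac{b_j}{b_{j-1}}\Big)^k\Big]+O(|\sigma|^{-c}e_j).$$
This is the modulation law of [JL1] for $\lambda_j=tb_j$. Part (c) follows from the choice of $\beta_j$ and $c_j$.

Finally, (13) depends holomorphically on the value of $X$, and all bounds are uniform in $|X|<\vartheta$. Cauchy's estimate in $X$ gives the last assertion. ∎

## 4. An expansion beyond all orders in $t$

The next lemma constructs the correction profiles. It reduces the error up to its projections $M=(M_j)$.

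**Lemma 3.** *In the setting of Lemma 2, suppose $|R|\le\eta|\sigma|^{-\nu}\theta m$ on $S_T\times\Omega$, with $\eta\lesssim1$ and $0\le\nu\le1$. There is $h$ on $S_{T+C}\times\Omega$ such that*
$$|h|\lesssim\eta|\sigma|^{-\nu}m,\qquad|\mathcal E(\Phi_\xi+g+h)|\lesssim\big(|M|+\eta|\sigma|^{-\nu-c}\big)\theta m .$$

*Proof.* Write $\eta_\sigma=\eta|\sigma|^{-\nu}$. By Lemma 1, solve $\mathcal Lh_0=-R$ with $|h_0|\lesssim\eta_\sigma m$. Choose $\alpha_j(\sigma)$ so that
$$f_j=P_j(h_0-\alpha_jZ_j)\quad\text{satisfies}\quad\int_0^1f_jZ_j\frac{d\rho}\rho=0 .$$
This is possible by (3). Directly, $|\alpha_j|\lesssim\eta_\sigma e_j$, so $|f_j|\lesssim\eta_\sigma\omega_j^2m$ by (6). Applying (12) to $h_0$ also gives
$$|\alpha_j|\lesssim e_j\big(|M_j|+\eta_\sigma|\sigma|^{-c}\big). \tag{14}$$

Solve $(D^2-k^2-P_j)h_j=f_j$ by
$$h_j=\Gamma(\rho/b_j)\int_0^\rho Z_jf_j\frac{d\rho'}{\rho'}-Z_j\int_{b_j}^\rho\Gamma(\rho'/b_j)f_j\frac{d\rho'}{\rho'}. \tag{15}$$
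For $|\rho|\ge q_j$, rewrite the first integral as $-\int_\rho^1$. On $|\rho|\ge q_J$ the weight $m\omega_j^{1/4}$ has slope at most $k-\frac14$. On $|\rho|\le q_J$ the bound on $f_j$ decays like $|\rho|^{k+2}$. The bounds on $\Lambda Q$ and $\Gamma$ therefore give
$$|h_j|+|Dh_j|+|D^2h_j|\lesssim\eta_\sigma\,m\,\hat\omega_j^{1/4}, \tag{16}$$
where $\hat\omega_j$ is $\omega_j$ evaluated at $\max(|\rho|,q_J)$.

Let $h=h_0+\sum_{j\geq1}h_j$ and $\bar P=\int_0^1F'(\Phi_\xi+g+zh)\,dz-k^2$. With all indices in $\{1,\dots,J\}$,
$$\begin{aligned}\mathcal E(\Phi_\xi+g+h)={}&\Big(\sum_jP_j-\bar P\Big)h-\sum_{i\ne j}P_ih_j\\&-\sum_j\rho^2(\partial_\sigma+D)(\partial_\sigma+D+1)h_j-\sum_j\alpha_jP_jZ_j .\end{aligned}$$
The first term is $O(\eta_\sigma|\sigma|^{-c}\theta m)$ by Lemma 2(b). So are the next two, by (16) and (6). The last is controlled by (14), since $e_j|P_jZ_j|\lesssim\theta m$. ∎

The projections are reduced by adjusting the scales. Let $(\mathcal A\xi)_j=\beta_j((k-2)\xi_j-k\xi_{j-1})$. The matrix $\mathcal A$ is lower triangular, with diagonal entries $1$ and $1+k\beta_{j-1}$ for $j\ge2$.

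**Lemma 4.** *Let $0<\delta\le\frac12$ and $|M|\le\eta|\sigma|^{-\delta}$ on $S_T$. There is $\tilde\xi$ on $S_T$, with jet $O(\eta|\sigma|^{-\delta})$, such that*
$$\sigma(\tilde\xi''-\tilde\xi')-\mathcal A\tilde\xi=-M+O(\eta|\sigma|^{-1-\delta}).$$

*Proof.* Solve $\sigma z'+\mathcal Az=M$, one component at a time, by integrating from $T$. The diagonal entries are at least $1$, so $|z|+|\sigma z'|\lesssim\eta|\sigma|^{-\delta}$.

Set $\tilde\xi(\sigma)=\int_0^\infty e^{-\tau}z(\sigma+\tau)\,d\tau$. Then $\tilde\xi-\tilde\xi'=z$, and $\tilde\xi',\tilde\xi''=O(\eta|\sigma|^{-1-\delta})$. The left side of the claimed equation equals $-M-\mathcal A\tilde\xi'$. ∎

Both lemmas preserve reality. Let $\Phi_0$ denote (11) with $\xi=0$.

**Proposition 5.** *For large real $\sigma$ and $0<\rho\le1$ there is a real smooth function $\Phi^\sharp$ such that*
$$\Phi^\sharp=\Phi_0+O(\sigma^{-c}\omega^k),\qquad\mathcal E(\Phi^\sharp)=O(\rho^{k+1}e^{-N\sigma})\quad\text{for every }N .$$
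*The same bounds hold after any number of derivatives $\partial_\sigma$ and $D$.*

*Proof.* Let $2\delta\le1$ be an exponent $c$ valid in Lemmas 2 and 3. Let $T_n=T+nC_*$, where $C_*\ge1$ covers the loss of domain in one use of each lemma. We construct $(\xi^n,g^n)$ on $S_{T_n}\times\Omega$, with jets $X^n$, such that $\phi^n=\Phi_{\xi^n}+g^n$ satisfies
$$|\mathcal E(\phi^n)|\le\eta_n|\sigma|^{-\delta}\theta m,\qquad|X^{n+1}-X^n|+\frac{|g^{n+1}-g^n|}m\lesssim\eta_n|\sigma|^{-\delta}, \tag{17}$$
where $\eta_0=CT^{-\delta}$ and $\eta_{n+1}=CT_n^{-\delta}\eta_n$.

For $\xi=0$ and $g=0$, Lemma 2 gives $R=O(\theta m)$ and $M=O(|\sigma|^{-2\delta})$. Lemma 3 with $\nu=0$ then produces $g^0$ with $|g^0|\le K_0m$ and error $O(|\sigma|^{-2\delta}\theta m)$. Set $\xi^0=0$ and $K=K_0+1$.

Given $(\xi^n,g^n)$, its projections satisfy $|M|\lesssim\eta_n|\sigma|^{-\delta}$. Let $\xi^{n+1}=\xi^n+\tilde\xi$, with $\tilde\xi$ from Lemma 4. By the last assertion of Lemma 2, the pair $(\xi^{n+1},g^n)$ has error $O(\eta_n|\sigma|^{-\delta}\theta m)$. Its projections are
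$$M+\sigma(\tilde\xi''-\tilde\xi')-\mathcal A\tilde\xi+O\big((|\xi^n|+|\tilde\xi|+|\sigma|^{-2\delta})\eta_n|\sigma|^{-\delta}\big)=O(\eta_n|\sigma|^{-2\delta}).$$
Lemma 3 with $\nu=\delta$ now gives $g^{n+1}$ with error $O(\eta_n|\sigma|^{-2\delta}\theta m)$, which yields (17).

The sum $\sum\eta_n$ tends to $0$ as $T\to\infty$. So for large $T$ the bounds $|g^n|\le Km$ and $|X^n|\le|\sigma|^{-\delta}$ persist, and the constants do not depend on $n$. In particular
$$\eta_n\le C^{n+1}(n!)^{-\delta},\qquad|\phi^{n+1}-\phi^n|\lesssim\eta_n|\sigma|^{-\delta}\omega^k .$$

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$\Phi^\sharp=\phi^0+\sum_{n\ge0}\chi(\sigma-T_{n+2})(\phi^{n+1}-\phi^n).$$
The first estimate follows from (7) and summation.

For $T_{n+2}\le\sigma\le T_{n+3}$ we have $\Phi^\sharp=(1-\chi)\phi^n+\chi\phi^{n+1}$. Hence
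$$\mathcal E(\Phi^\sharp)=(1-\chi)\mathcal E(\phi^n)+\chi\mathcal E(\phi^{n+1})+O\big(\eta_n(\rho^2+\omega^2)\omega^k\big)=O(\sigma^C\eta_n\rho^{k+1}).$$
Here $n\approx\sigma$, so $\eta_n\lesssim e^{-c\sigma\log\sigma}$. The derivative bounds follow from Cauchy's estimates for the $\phi^n$ on discs of radius $\approx1$ in $\sigma$ and $\approx\rho$ in $\rho$. For (NLW) we also use $\phi^n\approx\omega^k$ when differentiating $F$. ∎

## 5. From approximate to exact solutions

Let $\triangle=\{0<r\le t,\ t+r\le t_*\}$, with $t_*$ small. Let $0<\lambda\le\mu\le t$ be smooth functions of $t$ such that
$$|\mu'|+(\mu/\lambda)^{1/2}|\lambda'|+t|\mu''|+t|\lambda''|\to0\quad\text{as }t\to0. \tag{18}$$
Put
$$\ell=r+\mu,\qquad H=\frac r\ell+\frac{\lambda r}{(\lambda+r)^2}.$$
We write $f=O(r^p\ell^\infty)$ if $|\partial_t^nf|\le C_{n,N}r^p\ell^N$ for all $n$ and $N$.

**Lemma 6.** *Let $\Phi$ be smooth on $\triangle$, with $\mathcal E(\Phi)=O(r^{k+1}\ell^\infty)$. Suppose that for $|z|\le\ell$ the function $\mathcal V(t,r,z)=F'(\Phi+r^kz)-k^2$ is smooth and satisfies*
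$$|\mathcal V|\le C_0H,\qquad|\partial_t^n\partial_z^l\mathcal V|\lesssim_{n,l}H\ell^{-C_{n,l}} .$$
*Then, after decreasing $t_*$, there is a smooth $w$ on $\triangle$ with $\mathcal E(\Phi+w)=0$ and $w,Dw=O(r^k\ell^\infty)$.*

*Proof.* **A supersolution.** Let $\Psi=\log\ell+r/(\lambda+r)$ and $\Theta_N=r^ke^{N\Psi}$. Then $\Theta_N\approx_Nr^k\ell^N$, $D\Psi=H$ and $DH\ge-H$. Also
$$r/t\lesssim H,\qquad r^2/(\lambda+r)^2\lesssim(\mu/\lambda)^{1/2}H .$$
With (18), these give $r|\Psi_t|+r^2|\Psi_{tt}|=o(H)$. Since $k\ge\frac32$, for small $t_*$ and all $N>0$,
$$\frac{\mathcal L\Theta_N}{\Theta_N}=2kNH+N\,DH+N^2(H^2-r^2\Psi_t^2)-Nr^2\Psi_{tt}\ge NH. \tag{19}$$

**A positive inverse.** Work first in $r<t$, and let
$$\mathcal If(t,r)=\frac12\int_0^r\int_{|t'-t|\le r-r'}f(t',r')\,dt'dr' .$$
The region of integration lies in $\triangle$. The equation $\mathcal Lw=f$ is equivalent to
$$(\partial_r^2-\partial_t^2)(\sqrt r\,w)=(k^2-\tfrac14)r^{-2}\sqrt r\,w+r^{-3/2}f .$$
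It is therefore solved by
$$Gf=r^{-1/2}\sum_{n\ge0}\big(\mathcal I\,(k^2-\tfrac14)r^{-2}\big)^n\,\mathcal I(r^{-3/2}f),$$
provided the series converges. Every term is a positive operator that commutes with translations in $t$.

The function $\sqrt r\,\Theta_N$ has zero Cauchy data on $r=0$. D'Alembert's formula gives
$$\sqrt r\,\Theta_N=\mathcal I\big[(k^2-\tfrac14)r^{-2}\sqrt r\,\Theta_N+r^{-3/2}\mathcal L\Theta_N\big].$$
By (19) and induction on the partial sums, the series converges whenever $|f|\le H\Theta_N$, and then
$$|Gf|\le\Theta_N/N. \tag{20}$$

**The fixed point.** Let $\|w\|_N=\sup|w|/\Theta_N$. Starting from $w_0=0$, iterate
$$w_{i+1}=G\big(F(\Phi+w_i)-F(\Phi)-k^2w_i-\mathcal E(\Phi)\big).$$
Since $r\lesssim H$, every $t$-derivative of $\mathcal E(\Phi)$ is $O(H\Theta_N)$ for every $N$. Fix $N_0\ge2C_0+2$. By (20), the iteration contracts in $\|\cdot\|_{N_0}$, and it stays in $|w|\le r^k\ell$ if $t_*$ is small.

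We claim that $\sup_i\|\partial_t^nw_i\|_N<\infty$ for all $n$ and all $N\ge N_0$. Use induction on $n$. The $n$-th derivative of the nonlinear term is $\mathcal V\,\partial_t^nw_i$ plus terms bounded by $CH\ell^{-C}\sum_{l<n}|\partial_t^lw_i|$. The latter are $O(H\Theta_N)$, by the induction hypothesis with a larger $N$. Hence
$$\|\partial_t^nw_{i+1}\|_N\le\tfrac12\|\partial_t^nw_i\|_N+C_{n,N},$$
which proves the claim.

The limit $w$ is thus $O(r^k\ell^\infty)$ and solves the equation. The equation gives the same bound for $D^2w$, and interpolation on $[r/2,r]$ gives it for $Dw$. Differentiating the equation bounds all higher $r$-derivatives, locally uniformly up to $r=t$. So $w$ extends smoothly to the cone. ∎

**Application to $\Phi^\sharp$.** Let $\lambda_j=c_jt|\log t|^{-\beta_j}$ and take $\lambda=\mu=\lambda_J$. Then (18) holds, $t^2\le\ell\le2t$, and $r\lesssim\omega\lesssim H$.

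Since $t\partial_t=-(\partial_\sigma+D)$, Proposition 5 gives $\mathcal E(\Phi^\sharp)=O(r^{k+1}\ell^\infty)$. It also gives $|\partial_t^n\partial_z^l\mathcal V|\lesssim t^{-n}\omega$. For (NLW) this uses $\Phi^\sharp\approx\omega^k\gtrsim r^k$. Lemma 6 yields an exact smooth solution $\phi$ on $\triangle$.

Let $\phi_\infty=\sum_j\iota_jQ_\infty\in\{0,Q_\infty\}$. The solution has three properties.

- **(P1)** $|\partial_t^n\phi|\lesssim_n r^k$, locally uniformly in $t>0$. For (NLW), $\phi\gtrsim r^k$.
- **(P2)** The norm of $(\phi-\sum_j\iota_jQ(r/\lambda_j),\ \phi_t)$ on $r\le t$ tends to $0$ as $t\to0$.
- **(P3)** The function $\psi(t)=\phi(t,t)-\phi_\infty$ satisfies $|\psi|+t|\psi'|\lesssim|\log t|^{-k\beta_1}$.

Properties (P1) and (P3) follow directly from (11) and Proposition 5. For (P2), the difference $\phi-\sum_j\iota_jQ(r/\lambda_j)$ and its first $(\partial_\sigma,D)$-derivatives are
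$$O(\sigma^{-c}\omega^k+\rho^2\omega^k+\omega_0^k)=O(\sigma^{-c}\omega^{k-1/2}).$$
Moreover $\int_0^1\omega^{2k-1}d\rho/\rho\lesssim1$, and $\|\partial_tQ(r/\lambda_j)\|_{L^2(r\,dr)}\lesssim|\lambda_j'|\to0$.

## 6. Towers for $k=2$

Let $k=2$. For $d=6$ we work with $F=4\phi-\phi^2$ and check that $\phi$ stays positive. Then $F$ is smooth in all three models.

Let $0<\mu\le t$ be smooth, with $\mu',t\mu''\to0$, and let $\ell=r+\mu$. Call a smooth solution on $\triangle$ *$\mu$-regular* if
$$|\phi|\lesssim r/\ell,\qquad|\partial_t^n\phi|\lesssim_n r^2\ell^{-C_n},\qquad r^{-2}\phi\big|_{r=0}=a\mu^{-2}(1+o(1)),$$
and, for (NLW), $\phi\gtrsim r^2$.

Write $O^*(W)$ for a function whose $n$-th $t$-derivative is $O(\mu^{-C_n}W)$ for every $n\geq0$. The first two bounds above give $(D^2-4)\phi=r^2\phi_{tt}+F(\phi)-4\phi=O^*(r^4)$. Integrating from $r=0$,
$$\phi=aA(t)r^2+O^*(r^4),\qquad A=O^*(1). \tag{21}$$
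So the trace at $r=0$ exists, and the third condition says $A\sim\mu^{-2}$. The one-bubble solution of Section 5 is $\lambda_1$-regular.

**Proposition 7.** *Let $\phi$ be $\mu$-regular. There are a scale $\lambda$, with $\lambda'/\lambda\sim\sqrt\gamma/\mu$ and $\lambda=O(\mu^N)$ for all $N$, and a $\lambda$-regular solution $\tilde\phi$ on a smaller triangle, such that*
$$\tilde\phi=Q(r/\lambda)+\iota\phi+O^*(\min(r,\lambda)^2)+O(r^2\ell^\infty).$$
*The remainders satisfy the same bounds after applying $D$.*

*Proof.* **The scale.** Consider the Riccati equation $p'=\gamma A-p^2$. Since $\mu'\to0$, for each $\epsilon\in(0,1)$ the functions $(1\pm\epsilon)\sqrt\gamma/\mu$ are a supersolution and a subsolution near $t=0$. Take solutions equal to $\sqrt\gamma/\mu$ at times $t_i\to0$ and pass to a limit. This gives a solution $p\sim\sqrt\gamma/\mu$.

Let $\lambda=\exp\int p$, so that $\lambda''=\gamma A\lambda$. For each $N$, the ratio $\lambda/\mu^N$ is increasing near $0$, hence $\lambda=O(\mu^N)$. The equation for $\lambda$ gives $\lambda=O^*(\lambda)$, and (18) holds.

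**The ansatz.** Following [JL1], define profiles by
$$L\mathsf A=r^2(D+1)\Lambda Q,\qquad L\mathsf B=-r^2\Lambda Q+\iota a\gamma^{-1}r^2P .$$
By (3), both right sides are orthogonal to $\Lambda Q$ in $L^2(dr/r)$. Both are $O(\min(r^4,1))$. Variation of constants, as in (15), gives solutions that are $O(\min(r^2,1))$ with all their $D$-derivatives.

Writing $f_\lambda=f(r/\lambda)$, set
$$\Phi=Q_\lambda+\iota\phi+Y,\qquad Y=(\lambda')^2\mathsf A_\lambda+\lambda\lambda''\,\mathsf B_\lambda .$$
Then $|Y|\lesssim\mu^{-2}\min(r,\lambda)^2$ and $Y,DY=O^*(\min(r,\lambda)^2)$. The profile equations say that
$$(D^2-F'(Q_\lambda))Y=r^2\partial_t^2Q_\lambda+\iota aAr^2P_\lambda .$$
Consequently
$$\begin{aligned}-\mathcal E(\Phi)={}&r^2Y_{tt}+\iota P_\lambda(\phi-aAr^2)+\big[F(\Phi)-F(Q_\lambda+\iota\phi)-F'(Q_\lambda)Y\big]\\&+\big[F(Q_\lambda+\iota\phi)-F(Q_\lambda)-\iota F(\phi)-\iota P_\lambda\phi\big].\end{aligned}$$

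The first bracket is a combination of $Y\phi$ and $Y^2$ with smooth coefficients. The second, as a function of $(Q_\lambda,\phi)$, vanishes to second order at $\phi=0$. By (2) it also vanishes when $Q_\lambda=Q_\infty$. So it is a smooth multiple of $(Q_\lambda-Q_\infty)\phi^2$. Together with (21), this gives
$$\mathcal E(\Phi)=O^*(r^2\min(r,\lambda)^2)=O^*(r^3\lambda)=O(r^3\ell^\infty).$$

**The exact solution.** We have $|\mathcal V|\lesssim|P_\lambda|+|\phi|+|Y|+r^2\lesssim H$. For $n\ge1$,
$$|\partial_t^n\Phi|\lesssim\mu^{-C}\big[\min(r/\lambda,\lambda/r)^2+\min(r,\lambda)^2\big]+r^2\ell^{-C}\lesssim H\ell^{-C}.$$
In the last step we used $\ell\approx\mu$ for $r\le\mu$, and $\lambda=O(\mu^N)$ for $r\ge\mu$. Lemma 6 now gives a solution $\tilde\phi=\Phi+O(r^2\ell^\infty)$.

The upper bounds required for $\lambda$-regularity follow from $r+\lambda\le\ell$ and $\lambda=O(\mu^N)$. The trace at the axis is $a\lambda^{-2}+O(\mu^{-2})$.

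It remains to check positivity for (NLW). If $r\ge\lambda^{3/4}$, then $Y=o(r^2)$. If $r\le\lambda^{3/4}$, then $Q_\lambda\gtrsim r^2/\lambda\gg|Y|$. In both cases $\tilde\phi\gtrsim r^2$. ∎

The two remainders in Proposition 7, paired with their time derivatives, tend to $0$ in norm on $r\le t$. On the cone, $\tilde\phi-Q_\infty-\iota\phi$ and its first derivatives are $O(t^N)$ for all $N$. So (P1)–(P3) pass from $J$ bubbles to $J+1$. By induction they hold for $k=2$ and every $J$.

## 7. Proof of the theorem

In every case of the theorem we now have a smooth solution on $\triangle$ satisfying (P1)–(P3), with the stated scales.

**Smoothness at the axis.** On $\mathbb R^{2k+2}\setminus\{0\}$, the function $u=r^{-k}\phi$ satisfies
$$\Delta u=u_{tt}-r^{-k-2}\big(k^2r^ku-F(r^ku)\big).$$
The last term is a smooth function of $(r^2,u)$. For (NLW) this holds because $u\gtrsim1$.

By (P1), every $\partial_t^nu$ is locally bounded. So the equation and its $t$-derivatives hold in the sense of distributions across the origin. Elliptic regularity, applied to all the $\partial_t^nu$ simultaneously, shows that $u$ is smooth.

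**Extension outside the cone.** Fix a small $t_0\le t_*/2$. Extend $(\phi-\phi_\infty,\phi_t)(t_0)$ smoothly to $r\ge t_0$, with compact support and with exterior norm tending to $0$ as $t_0\to0$. To do this, take any smooth extension and join it, within a thin layer, to $(\psi(t_0),0)$ cut off at scale $t_0$.

Choose a globally Lipschitz $C^1$ function $\tilde F$ that equals $F$ near $\phi_\infty$ and satisfies $\mathcal G(\phi):=\int_{\phi_\infty}^\phi\tilde F\approx(\phi-\phi_\infty)^2$. Solve (1) with $\tilde F$ in
$$\{0\le t\le t_0,\ r\ge t,\ r>0\},$$
with the chosen Cauchy data at $t_0$ and the known values on $r=t$. In null coordinates this is a Volterra equation with a Lipschitz nonlinearity, and $r$ is bounded below on the domain of dependence of each point. So it has a unique $C^2$ solution, equal to $\phi_\infty$ for large $r$.

Let $E(t;I)=\int_I\big(\frac12\phi_t^2+\frac12\phi_r^2+r^{-2}\mathcal G(\phi)\big)r\,dr$. The energy identity and (P3) give
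$$E(t;[t,\infty))\le E(t_0;[t_0,\infty))+C\int_0^{t_0}|\log t'|^{-2k\beta_1}\frac{dt'}{t'} .$$
Since $2k\beta_1=k/(k-1)>1$, the right side is small when $t_0$ is small. The left side controls $\sup_{r\ge t}|\phi-\phi_\infty|^2$. Hence $\tilde F(\phi)=F(\phi)$ throughout.

Glue the interior and exterior solutions. Equation (1) expresses $\partial_U\partial_V(\sqrt r\,\phi)$ as a $C^1$ function of $(r,\phi)$. It follows successively that the jumps of $\partial_U(\sqrt r\,\phi)$ and $\partial_U^2(\sqrt r\,\phi)$ across $U=0$ are constant along the cone. They vanish at $t_0$, so the glued solution is $C^2$. For smooth $F$ the same argument applies to all orders. This proves part 1.

**The decomposition.** Put $(\phi_0^*,\phi_1^*)=(\phi-\phi_\infty,\phi_t)|_{t=0}$, which is defined for $r>0$. It has finite norm by Fatou's lemma.

Fix $\epsilon>0$. On $r\ge\epsilon$, the pair $(\phi-\phi_\infty,\phi_t)(t)$ converges to $(\phi_0^*,\phi_1^*)$ in norm. For $t<\epsilon$, the local energy inequality starting from time $0$ gives
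$$E(t;[t,\epsilon])\le E(0;(0,2\epsilon]),$$
and the right side tends to $0$ with $\epsilon$. Thus the convergence holds on all of $r\ge t$.

On $r\ge t$, the norm of $\sum_j\iota_jQ(r/\lambda_j)-\phi_\infty$ tends to $0$, because $\lambda_j\ll t$. On $r\le t$, the norm of $(\phi_0^*,\phi_1^*)$ tends to $0$. Together with (P2), this proves part 2. Part 3 holds by construction. ∎
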